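\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\hh}{\operatorname{ht}}
\newcommand{\Trans}{\operatorname{Trans}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Um}{\operatorname{Um}}
\newcommand{\GL}{\operatorname{GL}}
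\newcommand{\El}{\operatorname{E}}
\newcommand{\onto}{\twoheadrightarrow}

\title[Euler classes over arbitrary Noetherian rings]{Euler classes over arbitrary Noetherian rings\\ and a problem of Nori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative Noetherian ring of dimension $d$, and let $P$ be a projective $R$-module of rank $n$ with $2n\ge d+3$. We attach to $P$ an Euler class which vanishes if and only if $P$ has a free summand of rank one. It lies in a group which depends only on the class of $P$ in $K_0(R)$. Nothing is assumed about the singularities, the characteristic or the residue fields of $R$. For $n=d$ we recover the Euler class of Bhatwadekar and Sridharan, and so show that it is well defined without inverting $(d-1)!$. For a stably free module we obtain a complete obstruction in their $n$-th Euler class group.
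\end{abstract}

\maketitle

\section{Introduction}

This article concerns an old problem of Nori. Let $R$ be a commutative Noetherian ring of dimension $d$, and let $P$ be a projective $R$-module of rank $n$. If $n>d$, then $P$ has a unimodular element by Serre's theorem. Nori proposed that for smaller $n$ the existence of such an element should be decided by an Euler class, made from the zeros of a generic section (see \cite{Ma,BS98}). In topology such a class exists, and it is a complete obstruction when $2n\ge d+3$ \cite{Ko}. For singular rings the basic result is due to Bhatwadekar and Sridharan.

\begin{theorem}[\cite{BS00}]\label{BS}
Let $R$ be a Noetherian $\mathbb Q$-algebra of dimension $d\ge2$. Let $P$ be a projective $R$-module of rank $d$, with an isomorphism $\chi:L\to\wedge^dP$. The zeros of a generic section of $P$ define an element $e(P,\chi)$ of the Euler class group $E^d(R,L)$ which does not depend on the section. It vanishes if and only if $P$ has a unimodular element.
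\end{theorem}

Their proof that the class is well defined needs $(d-1)!$ to be invertible, because it rests on a theorem of Rao \cite{Rao} about unimodular rows over polynomial rings. Still for $n=d$, complete obstructions of a cohomological kind were found by Morel \cite{Mo} for smooth algebras over a perfect field, and by Schlichting \cite{Sch} for rings whose residue fields are all infinite. Neither applies to a singular finitely generated $\mathbb Z$-algebra. For arbitrary $P$ with $2n\ge d+3$, Mandal and Mishra \cite{MM} found a complete obstruction in a monoid of homotopy classes, under smoothness hypotheses over a field. As far as we know, the following has remained open.

\begin{question}\label{Q}
Let $R$ be any Noetherian ring of dimension $d$. Is the Euler class of Theorem \ref{BS} well defined over $R$? More generally, is there an Euler class which decides the splitting of all projective $R$-modules of rank $n$, when $2n\ge d+3$?
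\end{question}

We answer both parts affirmatively. A \emph{cycle} is a pair $(I,\omega)$, where $I$ is an ideal of height at least $n$ and $\omega:P\onto I/I^2$ is a surjection. It is \emph{global} if $\omega$ lifts to a surjection $P\onto I$. The group $E(R,P)$ is generated by the cycles, subject to two relations: comaximal cycles add, and all global cycles have the same class. This class is the \emph{Euler class} $e(P)$. Our first result is proved in Theorem \ref{main}.

\begin{theorem}\label{A}
Let $R$ be a Noetherian ring of dimension $d$, and let $P$ be a projective $R$-module of rank $n$ with $2n\ge d+3$. A cycle is global if and only if its class in $E(R,P)$ is $e(P)$. In particular, $P$ has a unimodular element if and only if $e(P)=0$.
\end{theorem}

One might suspect that a group built from $P$ only restates the problem. The next result shows that the group remembers very little of $P$. It is proved in Theorem \ref{inv} and Lemma \ref{matchings}.

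\begin{theorem}\label{B}
Let $R$, $P$ and $n$ be as in Theorem \ref{A}, and let $Q$ be another projective module of rank $n$.
\begin{enumerate}
\item A stable isomorphism between $P$ and $Q$ induces an isomorphism $E(R,P)\cong E(R,Q)$.
\item If $n=d$, then so does an isomorphism between $\wedge^dP$ and $\wedge^dQ$.
\end{enumerate}
\end{theorem}

Taking $Q=L\oplus R^{d-1}$ gives the following (see Theorem \ref{top}). For $d=2$ the factorial in \cite{BS00} is $1$, so there is nothing to remove.

\begin{theorem}\label{C}
Theorem \ref{BS} holds for every Noetherian ring of dimension $d\ge3$.
\end{theorem}

The method has a parallel in Banerjee's work \cite{Ba} on positively graded domains. There a completion theorem for unimodular rows is proved without inverting $d!$ \cite[Theorem 3.6 and Remark 3.8]{Ba}, in two steps. One first passes to pieces on which the dimension has dropped, so that the problem lies in the stable range. One then joins the local solutions by the homotopy of Swan and Weibel, which the grading provides and which keeps a prescribed vector fixed. This homotopy is cut, in the manner of Quillen \cite{Qu}, at a parameter $g$ which is close to $0$ on one piece and close to $1$ on the other \cite[Proposition 3.2]{Ba}. For matrices over an ungraded ring such a vector-fixing splitting does not exist in general \cite[Remark 3.4]{Ba}.

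Our ring has no grading, but the sections of $P$ are the $R$-points of the graded ring $\operatorname{Sym}(P)$. If the origin is placed at a section $\alpha$, then the Swan--Weibel homotopy of a section $\beta$ is the pencil $\alpha+T(\beta-\alpha)$. Every member of the pencil is non-zero wherever $\alpha\wedge\beta$ is, so the pencil can be cut without creating new zeros (Proposition \ref{split}). A general pencil degenerates only on a closed set of dimension at most $d-n+1\le n-2$, and there the stable range applies (Lemma \ref{align}). We cut a vector-fixing homotopy, following \cite{Ba}, in Lemma \ref{lift}. The passage from a moving lemma and an exchange principle to a statement about the group follows the pattern of \cite{BS00,BS02}.

\subsection{Stably free modules}
For $2n\ge d+3$, Bhatwadekar and Sridharan \cite{BS02} defined an $n$-th Euler class group $E^n(R)$, and proved Theorem \ref{A} for free $P$. Over regular rings containing an infinite field they also treated modules defined by one unimodular row. Maps from orbits of unimodular rows to Euler class groups of singular rings were constructed by van der Kallen \cite{vdK} and by Das and Zinna \cite{DZ}, again in the presence of an infinite field. Recently Subarna Mandal \cite{SM} treated stably free modules over certain affine algebras. We remove all hypotheses on the ring (see Theorem \ref{sf}).

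\begin{theorem}\label{D}
Let $R$ be a Noetherian ring of dimension $d$, and let $2n\ge d+3$. A stably free $R$-module of rank $n$, with a chosen stable trivialization, has an Euler class in $E^n(R)$. This class vanishes if and only if the module has a unimodular element.
\end{theorem}

For smooth algebras, $E^n(R)$ has been compared with motivic cohomotopy by Asok and Fasel \cite{AF}. We prove no such comparison for singular rings, and we make no claim outside the range $2n\ge d+3$.

\subsection{Layout of the article}
Section \ref{prelim} contains the definitions, a general position lemma and some stable range facts. Section \ref{pencils} studies pencils of sections. Theorem \ref{A} is proved in Section \ref{mainsec}, and Theorem \ref{B} in Section \ref{stable}. Section \ref{apps} gives the applications, including Theorems \ref{C} and \ref{D}.

\subsection{Convention}
Rings are commutative and Noetherian, of finite Krull dimension. Modules are finitely generated, and projective modules have constant rank. The unit ideal has infinite height. We write $\kappa(\fp)$ for the residue field at a prime $\fp$, and $D(\fa)$ for the set of primes not containing $\fa$. Throughout, $d=\dim R$ and $P$ is a projective $R$-module of rank $n$. The case $n>d$ is Serre's theorem, so we assume
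\[
n\le d\le 2n-3 .
\]
Thus $n\ge3$, and an ideal $I$ of height at least $n$ satisfies $\dim R/I\le d-n\le n-3$.

\section{Preliminaries}\label{prelim}

We fix the terminology, and then collect the tools which do not involve pencils.

\begin{definition}\label{defs}
\begin{enumerate}
\item A \emph{section} is an element of $P^*=\Hom(P,R)$. For sections $\alpha,\beta$, let $\fd(\alpha,\beta)$ be the ideal generated by all $\alpha(p)\beta(q)-\alpha(q)\beta(p)$ with $p,q\in P$. It is contained in $\alpha(P)\cap\beta(P)$.
\item An \emph{oriented ideal} is a pair $x=(I,\omega)$, where $\omega:P\to I/I^2$ is surjective. It is a \emph{cycle} if $\hh I\ge n$. The \emph{empty cycle} is $\varnothing=(R,0)$.
\item We call $x=(I,\omega)$ \emph{disjoint} from an ideal $\fb$ if $I+\fb=R$. If $y=(J,\omega')$ and $I+J=R$, then $x$ and $y$ are \emph{disjoint}. In that case $IJ/(IJ)^2=I/I^2\oplus J/J^2$, and we put $x+y=(IJ,(\omega,\omega'))$.
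\item A section $\alpha$ defines the oriented ideal $Z(\alpha)=(\alpha(P),\bar\alpha)$. Oriented ideals of this form are \emph{global}. The section is \emph{generic} if $Z(\alpha)$ is a cycle.
\item $E(R,P)$ is the abelian group with one generator $[x]$ for each cycle $x$, and with the relations $[x+y]=[x]+[y]$ for disjoint cycles and $[Z(\alpha)]=[Z(\beta)]$ for generic sections. We put $e(P)=[Z(\alpha)]$ for any generic $\alpha$.
\item A \emph{transvection} of a projective module $N$ is an automorphism $1+p\otimes\phi$, where $p\in N$, $\phi\in N^*$, $\phi(p)=0$, and $p$ or $\phi$ is unimodular. The transvections generate a group $\Trans(N)$. They have trivial class in $K_1$.
\end{enumerate}
\end{definition}

Note that $[\varnothing]=0$, and that $P$ has a unimodular element exactly when $\varnothing$ is global. We shall quote two classical results.

\begin{theorem}\label{classical}
Let $S$ be a ring.
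\begin{enumerate}
\item {\rm(Eisenbud--Evans \cite{EE})} Let $M$ be an $S$-module with $\dim_{\kappa(\fp)}M\otimes\kappa(\fp)>\dim S$ for all primes $\fp$. Then some element of $M$ is non-zero in every $M\otimes\kappa(\fp)$. In particular, a projective module of rank greater than $\dim S$ has a unimodular element.
\item {\rm(Vaser\v ste\u\i n \cite{Va})} If $r\ge\max(3,\dim S+2)$, then a matrix in $\GL_r(S)$ with trivial class in $K_1(S)$ lies in the elementary subgroup $\El_r(S)$.
\end{enumerate}
\end{theorem}

For $k=1$ the next lemma is also a form of the theorem of Eisenbud and Evans. We need two conditions at once, over arbitrary residue fields, so we give a proof.

\begin{lemma}\label{gp}
Let $S$ be a ring, $\fa$ an ideal, $M$ an $S$-module and $m\in M$. Let $M_1,\dots,M_k$ be quotients of $M$ which are locally free of rank $r$ on $D(\fa)$. Then there is $m'\in m+\fa M$ with the following property. If $\fp\in D(\fa)$ and $m'$ vanishes in some $M_i\otimes\kappa(\fp)$, then either $\hh\fp\ge r$, or $k>1$ and $\fp$ is maximal.
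\end{lemma}

\begin{proof}
Let $m_1,\dots,m_l$ generate $\fa M$. For a prime $\fq$ of $S[T_1,\dots,T_l]$, write $\fp=\fq\cap S$ and
\[
\delta(\fq)=\operatorname{trdeg}_{\kappa(\fp)}\kappa(\fq)-\hh\fp .
\]
By the dimension inequality \cite[Theorem 15.5]{Mat}, $\fq\subsetneq\fq'$ implies $\delta(\fq')<\delta(\fq)$.

Let $Y_l$ be the set of $\fq$ such that $\fp\in D(\fa)$ and $m+\sum T_jm_j$ vanishes in some $M_i\otimes\kappa(\fq)$. If $k>1$, we discard those $\fq$ for which $\fp$ is maximal. Each fibre of $Y_l$ over $S$ is a union of at most $k$ affine subspaces of codimension $r$. Hence $\delta\le l-r$ on $Y_l$.

The set $Y_l$ has finitely many minimal elements. For each such $\fq$, the elements $c\in S$ with $T_l-c\in\fq$ form at most one coset of $\fp$. We thus obtain distinct primes $\fp_1,\dots,\fp_h$, and finitely many forbidden residues modulo each. If $k=1$, the fibres are irreducible, so at most one residue is forbidden modulo each $\fp_j$. If $k>1$, the domain $S/\fp_j$ is not a field, so its non-zero ideals are infinite.

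Number the primes so that $\fp_i\not\subset\fp_j$ for $i<j$. The ideal $\fp_1\cdots\fp_{j-1}$ has non-zero image in $S/\fp_j$. So an element which avoids the forbidden residues at $\fp_1,\dots,\fp_{j-1}$ can be corrected at $\fp_j$ by an element of this ideal. We conclude that there is $c\in S$ such that $T_l-c$ lies in no minimal element of $Y_l$.

Substituting $T_l=c$ gives a set $Y_{l-1}$ on which $\delta\le l-1-r$. Its fibres are again unions of at most $k$ affine subspaces. After $l$ steps we obtain $m'$, and the inequality $\delta\le-r$ on $Y_0$ is the assertion.
\end{proof}

In particular, generic sections exist. The next lemma separates the zeros of a section which lie on a given closed set from the others.

\begin{lemma}\label{part}
Let $\alpha$ be a section and $\fc$ an ideal with $\fc\subset\alpha(P)+\fc^2$. Put $I=\alpha(P)+\fc$. Then
\[
Z_\fc(\alpha):=(I,\ \alpha\bmod I^2)
\]
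is an oriented ideal, which depends only on $\alpha$ modulo $\fc^2$. There is a unique oriented ideal $y$, disjoint from $\fc$, such that $Z(\alpha)=Z_\fc(\alpha)+y$. There exists $t\in1+\fc$ with $t\fc\subset\alpha(P)$, and for any such $t$ the ideal of $y$ is $\alpha(P)+tR$.
\end{lemma}

\begin{proof}
The first assertion holds because $\fc^2\subset I^2$. Nakayama's lemma, applied to $I/\alpha(P)$, gives $t$. The ideal $J=\alpha(P)+tR$ is comaximal with $\fc$, and $IJ\subset\alpha(P)\subset I\cap J=IJ$. For uniqueness, note that the ideal of $y$ must be the unit ideal at primes containing $\fc$, and must agree with $\alpha(P)$ at all other primes.
\end{proof}

We now recall the moving lemma (cf.\ \cite{BS00,BS02}).

\begin{lemma}\label{move}
Let $x=(I,\omega)$ be a cycle, and let $\fb$ be an ideal with $\dim R/\fb<n$. Then there is a cycle $y$, disjoint from $x$ and from $\fb$, such that $x+y$ is global.
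\end{lemma}

\begin{proof}
Lift $\omega$ to a section $\alpha$. By Lemma \ref{gp} over $R/\fb$, we may change $\alpha$ by an element of $I^2P^*$ so that it has no zeros on $V(\fb)\setminus V(I)$. By the same lemma over $R$, we may then change it by an element of $I^2\fb P^*$ so that its zeros outside $V(I\fb)$ have height at least $n$. Apply Lemma \ref{part} with $\fc=I$.
\end{proof}

Part (1) of the following lemma is due to Bhatwadekar and Roy \cite{BR}.

\begin{lemma}\label{trans}
\begin{enumerate}
\item Let $\fb+J=R$. Every element of $\Trans(P/\fb P)$ lifts to an automorphism of $P$ which is the identity modulo $J$.
\item Let $N=N_1\oplus N_2$ be a projective module such that $N_2$ has a unimodular element. If $\nu$ is a linear map from one summand to the other, extended by zero, then $1+\nu\in\Trans(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p\in P$ and $\phi\in P^*$ represent a transvection. Suppose that $p$ is unimodular modulo $\fb$; the other case is dual. Choose $\psi\in P^*$ and $c\in J$ with $\psi(p)\equiv c\equiv1$ modulo $\fb$. The section $\phi'=c\,(\psi(p)\phi-\phi(p)\psi)$ kills $p$, and $1+p\otimes\phi'$ is the required lift.

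(2) The module $N_2$ is generated by its unimodular elements. So a map $\nu:N_1\to N_2$ is a sum of maps $p_i\otimes\phi_i$, with $p_i\in N_2$ unimodular and $\phi_i\in N_1^*$. Then $1+\nu=\prod(1+p_i\otimes\phi_i)$. The other case is dual.
\end{proof}

The last lemma of this section is the usual relative stable range argument, twisted by a module of rank one.

\begin{lemma}\label{range}
Let $N$ and $\Lambda$ be projective modules over a ring $S$, of ranks $r\ge\dim S+2$ and $1$. Let $\pi,\lambda:N\to\Lambda$ be surjections which agree modulo an ideal $\fj$. Then $\lambda\sigma=\pi$ for some $\sigma\in\Trans(N)$ which is the identity modulo $\fj$.
\end{lemma}

\begin{proof}
By Theorem \ref{classical}(1), the module $\ker\pi\otimes\Lambda^*$ has a unimodular element. So we may write $N=\Lambda\oplus N'\oplus\Lambda$ with $\pi=(0,0,1)$. Then $\lambda=(b,u,a)$, where $b$, $u$ and $a-1$ vanish modulo $\fj$. Each move below is composition with an automorphism $1+\nu$, where $\nu$ is a map between a copy of $\Lambda$ and its complement. Such an automorphism lies in $\Trans(N)$, by Theorem \ref{classical}(1) and Lemma \ref{trans}(2).

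By Lemma \ref{gp} with $\fa=b^2S$, there is $\psi$ such that $(u,a)+b^2\psi$ is surjective. The move with $\nu=b\psi$ therefore makes $(u,a)$ surjective. A second move, with entries in $\fj$, then replaces $b$ by $1-a$. Let $\tau$ be the move which adds the first coordinate to the last. It gives $(b,u,1)$. A move with entries in $\fj$ now gives $(0,0,1)$, and $\tau^{-1}$ fixes this row. The product of the five moves is the identity modulo $\fj$.
\end{proof}

\section{Pencils of sections}\label{pencils}

We begin with the counterpart of the splitting in \cite[Proposition 3.2]{Ba}. Evaluated at a suitable parameter, the pencil through $\alpha$ and $\beta$ has the zeros of $\beta$ on one piece and the zeros of $\alpha$ on the other.

\begin{proposition}\label{split}
Let $\alpha,\beta$ be sections and $\fc$ an ideal with $\fc\subset\fd(\alpha,\beta)+\fc^2$. Write $Z(\alpha)=Z_\fc(\alpha)+y$ as in Lemma \ref{part}. Then there is $g\in R$ such that $\gamma=\alpha+g(\beta-\alpha)$ satisfies
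\[
\gamma\equiv\beta\pmod{\fc^2}\qquad\text{and}\qquad Z(\gamma)=Z_\fc(\beta)+y .
\]
\end{proposition}

\begin{proof}
Put $\fd=\fd(\alpha,\beta)$. By Nakayama's lemma there is $t\in1+\fc$ with $t\fc\subset\fd$. Choose $g\in t^2R$ with $1-g\in\fc^2$. Then $\gamma\equiv\beta$ modulo $\fc^2$, and $\gamma\equiv\alpha$ modulo $t^2$.

We have $\fd(\alpha,\gamma)=g\fd$ and $\fd(\gamma,\beta)=(1-g)\fd$. Both ideals lie in $\gamma(P)$, so $\fd\subset\gamma(P)$. Hence the same element $t$ serves for $\alpha$ and for $\gamma$ in Lemma \ref{part}. The two ideals $\alpha(P)+tR$ and $\gamma(P)+tR$ coincide, and $\gamma\equiv\alpha$ modulo the square of this ideal. Therefore $Z(\gamma)=Z_\fc(\gamma)+y=Z_\fc(\beta)+y$.
\end{proof}

The next lemma uses the drop in dimension.

\begin{lemma}\label{align}
Let $\fc$ be an ideal with $\dim R/\fc\le n-2$. Let $\alpha,\alpha'$ be sections such that $\fd(\alpha,\alpha')\subset\fc$ and $\alpha(P)+\alpha'(P)+\fc=R$. Put $I=\alpha(P)+\fc$. Let $\beta$ be a section with $\beta(P)+\fc=I$ and $\beta\equiv\alpha$ modulo $I^2$. Then there is $\sigma\in\Trans(P/\fc^2P)$ such that $\beta\sigma=\alpha$ over $R/\fc^2$.
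\end{lemma}

\begin{proof}
We work over $S=R/\fc^2$, and put $N=P/\fc^2P$. Modulo $\fc$, the entries of the map $(\alpha,\alpha'):N\to S^2$ generate the unit ideal, and its $2\times2$ minors vanish. So modulo $\fc$ its image is a direct summand of rank one. Lifting an idempotent, we obtain $N=N_1\oplus\Lambda$, where $\Lambda$ has rank one and $\alpha(N_1)\subset\fc$.

Let $\pi:N\to\Lambda$ be the projection, and let $a$ be the restriction of $\alpha$ to $\Lambda$. Then $\alpha=\alpha_1+a\pi$, where $\alpha_1$ takes values in $\fc$. Since $I=a(\Lambda)+\fc$ and $\fc^2=0$, we have
\[
I^2=a(I\Lambda)\qquad\text{and}\qquad \fc I=a(\fc\Lambda).
\]

Suppose that $\beta-\alpha$ takes values in $a(\fj\Lambda)$ for an ideal $\fj\subset I$. As $N$ is projective, we can write $\beta=\alpha_1+a\lambda$, where $\lambda:N\to\Lambda$ agrees with $\pi$ modulo $\fj$. The map $\lambda$ is surjective at primes containing $I$. At any other prime $\beta$ is non-zero and $\alpha_1$ is zero, so $\lambda$ is surjective there too. By Lemma \ref{range} there is $\sigma\in\Trans(N)$, equal to the identity modulo $\fj$, with $\lambda\sigma=\pi$. Then
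\[
\beta\sigma-\alpha=\alpha_1(\sigma-1)
\]
takes values in $\fc\fj$.

Apply this first with $\fj=I$. The new difference takes values in $\fc I=a(\fc\Lambda)$. Apply it again with $\fj=\fc$. The difference now takes values in $\fc^2=0$.
\end{proof}

Combining the two results, we can exchange one end of a pencil for the other inside a global oriented ideal.

\begin{proposition}\label{transport}
Let $\fc$ be an ideal with $\dim R/\fc\le n-2$. Let $\alpha,\alpha'$ be sections such that
\[
\fd(\alpha,\alpha')+\fc^2=\fc\qquad\text{and}\qquad\alpha(P)+\alpha'(P)+\fc=R .
\]
Let $w$ be an oriented ideal disjoint from $\fc$. Then $Z_\fc(\alpha)+w$ is global if and only if $Z_\fc(\alpha')+w$ is global.
\end{proposition}

\begin{proof}
By symmetry it is enough to prove one implication. Let $Z(\beta)=Z_\fc(\alpha)+w$, and let $J$ be the ideal of $w$. The section $\beta$ satisfies the hypotheses of Lemma \ref{align}. By Lemma \ref{trans}(1), the automorphism given by that lemma lifts to an automorphism of $P$ which is the identity modulo $J$. Compose $\beta$ with this lift. Its image does not change, and neither does its class modulo $J^2$. So we may assume that $\beta\equiv\alpha$ modulo $\fc^2$.

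Now $Z(\beta)=Z_\fc(\beta)+w$ and $\fd(\beta,\alpha')+\fc^2=\fc$. Proposition \ref{split}, applied to $\beta$ and $\alpha'$, gives a section $\gamma$ with $Z(\gamma)=Z_\fc(\alpha')+w$.
\end{proof}

We need two sources of pencils. The first joins any two generic sections through a third.

\begin{lemma}\label{third}
Let $\alpha,\alpha'$ be generic sections, and let $w$ be a cycle disjoint from $Z(\alpha)$ and from $Z(\alpha')$. Then there is a section $\gamma$ such that, for $\beta=\alpha$ and for $\beta=\alpha'$,
\begin{enumerate}
\item $\dim R/\fd(\beta,\gamma)\le d-n+1$;
\item $w$ is disjoint from $\fd(\beta,\gamma)$;
\item $\beta(P)+\gamma(P)=R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the ideal of $w$, and put $\fa=\alpha(P)\,\alpha'(P)\,J$. Then $\dim R/\fa\le d-n\le n-3$. Every fibre of $P^*/(R\alpha+R\alpha')$ has dimension at least $n-2$. By Theorem \ref{classical}(1) over $R/\fa$, there is a section $\gamma$ which lies outside the span of $\alpha$ and $\alpha'$ at every prime containing $\fa$. This gives (2) and (3), and these persist if $\gamma$ is changed by an element of $\fa P^*$.

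On $D(\fa)$ the modules $P^*/R\alpha$ and $P^*/R\alpha'$ are locally free of rank $n-1$. There the vanishing of $\gamma$ in $P^*/R\beta$ is defined by $\fd(\beta,\gamma)$. Apply Lemma \ref{gp} to these two quotients. Afterwards, a prime containing $\fd(\beta,\gamma)$ either contains $\fa$, or has height at least $n-1$, or is maximal. This gives (1).
\end{proof}

The second source provides negatives of cycles, even when $P$ has no unimodular element.

\begin{lemma}\label{negative}
Let $y=(I,\omega)$ be a cycle disjoint from an ideal $\fb$. Then there are a cycle $\bar y=(\bar I,\bar\omega)$ disjoint from $y$, and an ideal $\fc\subset I\cap\bar I$, with the following properties.
\begin{enumerate}
\item $\fc+\fb=R$ and $\hh\fc\ge n-1$.
\item An oriented ideal $w$ disjoint from $\fc$ is global if and only if $y+\bar y+w$ is global.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $I\ne R$. Since $\dim R/I\le n-2$, the module $P/IP$ has a free summand of rank two. Hence there is $t\in\fb\cap(1+I)$ with $P_t=N\oplus R_t\oplus R_t$, where $N$ has rank $n-2$. As $t$ is a unit modulo $I^2$, the map $\omega$ is represented by a triple $(\nu,u,a)$ with $\nu\in IN^*$ and $u,a\in I$. We choose the three entries in turn, within their classes modulo $I^2$.

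Take $u\in1+tR$. By Lemma \ref{gp} with $\fa=tI^2$, we may assume that $u$ lies in no minimal prime of $R$. The element $t$ is a unit in $R/uR$, so $N/uN$ is a projective module over that ring. By Lemma \ref{gp} over $R/uR$, we may assume that the zeros of $\nu$ outside $V(I)$ have height at least $n-2$ in $R/uR$. Let $\fc$ be the kernel of the surjection
\[
R\longrightarrow R_t/(\nu(N)+uR_t).
\]
Then $u\in\fc\subset I$, and (1) holds.

By Lemma \ref{gp} over $R/\fc$, we may assume that $a$ lies in no minimal prime of $\fc$ outside $V(I)$. Then $K=\fc+aR$ has height at least $n$, and $K+I^2=I$. By Nakayama's lemma, $K=I\cap\bar I$ for an ideal $\bar I$ comaximal with $I$.

Since $t$ is a unit modulo $\fc^2$, there are sections $\alpha,\phi\in P^*$ which are congruent to $(\nu,u,a)$ and $(0,0,1)$ modulo $\fc^2$. We have $\fd(\alpha,\phi)+\fc^2=\fc$ and $Z_\fc(\phi)=\varnothing$. The cycle $Z_\fc(\alpha)$ has ideal $K$, and so it equals $y+\bar y$ for an orientation $\bar\omega$ of $\bar I$. Finally $\dim R/\fc\le d-n+1\le n-2$, so (2) follows from Proposition \ref{transport}.
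\end{proof}

\section{Main theorem}\label{mainsec}

We first show that one global cycle may be replaced by any other.

\begin{lemma}\label{replace}
Let $z,z'$ be global cycles, and let $w$ be a cycle disjoint from both. If $z+w$ is global, then so is $z'+w$.
\end{lemma}

\begin{proof}
Write $z=Z(\alpha)$ and $z'=Z(\alpha')$, and let $\gamma$ be as in Lemma \ref{third}. For $\fc=\fd(\alpha,\gamma)$ we have $Z_\fc(\alpha)=z$ and $Z_\fc(\gamma)=Z(\gamma)$. So $Z(\gamma)+w$ is global by Proposition \ref{transport}. The same proposition, with $\fc=\fd(\gamma,\alpha')$, shows that $z'+w$ is global.
\end{proof}

The next proposition takes the place of the addition and subtraction principles of \cite{BS00,BS02}. It does not require $P$ to have a unimodular element.

\begin{proposition}\label{four}
Let $x,x',y,y'$ be cycles such that each of $x,x'$ is disjoint from each of $y,y'$. If $x+y$, $x'+y$ and $x+y'$ are global, then so is $x'+y'$.
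\end{proposition}

\begin{proof}
Suppose first that $y$ and $y'$ are disjoint. Apply Lemma \ref{negative} to $y$, taking for $\fb$ the product of the ideals of $x$, $x'$ and $y'$. Since $x+y'$ is global, so is
\[
(x+y)+(y'+\bar y).
\]
By Lemma \ref{replace} we may replace the global cycle $x+y$ in this sum by $x'+y$. So $y+\bar y+(x'+y')$ is global. By Lemma \ref{negative}(2), so is $x'+y'$.

In general, use Lemma \ref{move} to find a cycle $y''$, disjoint from all four, such that $x+y''$ is global. The first case, applied to $y$ and $y''$, shows that $x'+y''$ is global. Applied to $y''$ and $y'$, it shows that $x'+y'$ is global.
\end{proof}

We can now prove Theorem \ref{A}.

\begin{theorem}\label{main}
Let $R$ be a ring of dimension $d$, and let $P$ be a projective $R$-module of rank $n$ with $2n\ge d+3$.
\begin{enumerate}
\item Every element of $E(R,P)$ is the class of a cycle.
\item A cycle $x$ is global if and only if $[x]=e(P)$.
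\item $P$ has a unimodular element if and only if $e(P)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For cycles $x,x'$, write $x\approx x'$ if there is a cycle $y$, disjoint from both, such that $x+y$ and $x'+y$ are global. By Proposition \ref{four}, this implies:
\begin{equation}\label{key}
\text{for every cycle $y$ disjoint from $x$ and $x'$,\quad $x+y$ is global}\iff\text{$x'+y$ is global.}
\end{equation}
By \eqref{key} and Lemma \ref{move}, $\approx$ is an equivalence relation. Let $\mathcal E$ be the set of classes. Two applications of Lemma \ref{move} show that every class has a representative disjoint from any given finite set of cycles.

We claim that the sum of disjoint representatives is well defined on $\mathcal E$. Suppose first that $x\approx x'$, and that both are disjoint from $z$. Choose a cycle $y$, disjoint from $x,x',z$, such that $x+z+y$ is global. By \eqref{key}, $x'+z+y$ is global, so $x+z\approx x'+z$. In general, suppose that $x\approx x'$ and $z\approx z'$, and that $x+z$ and $x'+z'$ are defined. Choose $z''\approx z$ disjoint from $x$ and $x'$. Then
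\[
x+z\approx x+z''\approx x'+z''\approx x'+z' .
\]
This proves the claim. Hence $\mathcal E$ is a commutative monoid, with neutral element $\varnothing$.

Let $y$ be a cycle, and let $\bar y$ and $\fc$ be as in Lemma \ref{negative}, with $\fb=R$. Lemma \ref{move}, applied to $\varnothing$, gives a global cycle $w$ disjoint from $\fc$. Then $y+\bar y+w$ is global, so $y+\bar y\approx\varnothing$. Thus $\mathcal E$ is a group.

Any two global cycles are equivalent, as one sees by taking $y=\varnothing$. So the defining relations of $E(R,P)$ hold in $\mathcal E$, and we obtain a homomorphism $E(R,P)\to\mathcal E$. Conversely, if $x+y$ and $x'+y$ are global, then $[x]=e(P)-[y]=[x']$. So $x\mapsto[x]$ defines a homomorphism $\mathcal E\to E(R,P)$, inverse to the first. This proves (1).

If $[x]=e(P)$, then $x$ is equivalent to a global cycle. Taking $y=\varnothing$ in \eqref{key}, we see that $x$ is global. The converse holds by definition. This proves (2), and (3) is the case $x=\varnothing$.
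\end{proof}

\section{Dependence on the module}\label{stable}

To compare the groups of two modules, we must know that the class of a cycle is insensitive to stably elementary changes of orientation. We deform such a change to the identity by a homotopy which fixes the auxiliary coordinates, and then cut the homotopy (compare \cite[Proposition 3.2 and Theorem 3.12]{Ba}).

\begin{lemma}\label{lift}
Let $I$ be an ideal with $\dim R/I\le n-3$. An automorphism $\sigma$ of $P/IP$ with trivial class in $K_1(R/I)$ lifts to an automorphism of $P$.
\end{lemma}

\begin{proof}
Put $S=R/I$ and $N=P/IP$. Choose $N'$ with $N\oplus N'\cong S^k$ such that $\sigma\oplus1_{N'}$ is a product of elementary matrices. Multiply their off-diagonal entries by $T$, add the identity of $N$, and identify $N'\oplus N$ with $S^k$. We obtain
\[
\epsilon(T)\in\Aut\big((N\oplus S^k)[T]\big),\qquad \epsilon(0)=1,\qquad\epsilon(1)=\sigma\oplus1,
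\]
with trivial class in $K_1(S[T])$.

Let $\pi$ be the last coordinate. Then $\pi\epsilon(T)$ agrees with $\pi$ modulo $T^2-T$. Since $\dim S[T]\le n-2$, Lemma \ref{range} gives a product of transvections $\eta(T)$ with $\eta(0)=\eta(1)=1$ and $\pi\epsilon\eta=\pi$. The restriction of $\epsilon\eta$ to $\ker\pi$ has the same properties as $\epsilon$, with $k-1$ in place of $k$. After $k$ steps we have $\sigma(T)\in\Aut(N[T])$, with trivial class in $K_1(S[T])$, such that $\sigma(0)=1$ and $\sigma(1)=\sigma$.

Let $\fm\supset I$ be a maximal ideal. By Theorem \ref{classical}(2), $\sigma(T)$ is elementary over $S_\fm[T]$. So there is $s\in R\setminus\fm$ such that $P_s$ is free and $\sigma(T)\in\El_n(S_s[T])$. Lift it to $\tilde\sigma(T)\in\El_n(R_s[T])$, and put
\[
\tau(X,Y)=\tilde\sigma(X)^{-1}\tilde\sigma(X+Y),
\]
so that $\tau(X,0)=1$.

We now clear denominators as in \cite{Qu}. For large $h$, both $\tau(X,s^hY)$ and its inverse come from elements of $1+Y\End(P)[X,Y]$. Consider the identities which say that these two elements are mutually inverse, and that the first reduces modulo $I$ to $\sigma(X)^{-1}\sigma(X+s^hY)$. They hold modulo $Y$, and they hold after inverting $s$. So they hold exactly once $Y$ is replaced by $s^{h'}Y$ with $h'$ large. Hence, after increasing $h$, the automorphism
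\[
\sigma(g)^{-1}\sigma(g+cs^h)
\]
lifts to $\Aut(P)$ for all $g,c\in R$.

Finitely many such elements $s_1,\dots,s_l$ generate the unit ideal of $S$. For a common $h$, choose $c_i\in R$ with $\sum c_is_i^h\equiv1$ modulo $I$, and put $g_j=\sum_{i\le j}c_is_i^h$. Then $\sigma=\prod_{j=1}^l\sigma(g_{j-1})^{-1}\sigma(g_j)$, and every factor lifts.
\end{proof}

\begin{corollary}\label{orient}
Let $(I,\omega)$ be a cycle, and let $\sigma\in\Aut(P/IP)$ have trivial class in $K_1(R/I)$. Then $[(I,\omega\sigma)]=[(I,\omega)]$ in $E(R,P)$.
\end{corollary}

\begin{proof}
By Lemma \ref{move}, $(I,\omega)+y=Z(\alpha)$ for some cycle $y=(J,\omega')$. By Lemma \ref{lift}, the automorphism $(\sigma,1)$ of $P/IJP$ lifts to $\tilde\sigma\in\Aut(P)$. Then $Z(\alpha\tilde\sigma)=(I,\omega\sigma)+y$.
\end{proof}

\begin{definition}
Let $Q$ be a projective module of rank $n$. A \emph{matching} $\Theta$ from $Q$ to $P$ assigns to each ideal $\fb$ with $\dim R/\fb\le d-n+1$ a non-empty set $\Theta(\fb)$ of isomorphisms $Q/\fb Q\to P/\fb P$, such that:
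\begin{enumerate}
\item if $\fb\subset\fb'$, then reduction maps $\Theta(\fb)$ into $\Theta(\fb')$;
\item if $\hh\fb\ge n$ and $\theta,\theta'\in\Theta(\fb)$, then $\theta^{-1}\theta'$ has trivial class in $K_1(R/\fb)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{inv}
A matching $\Theta$ from $Q$ to $P$ induces an isomorphism
\[
\Theta^*:E(R,P)\longrightarrow E(R,Q),\qquad[(I,\omega)]\longmapsto[(I,\omega\theta)]\quad(\theta\in\Theta(I)).
\]
\end{theorem}

\begin{proof}
For a cycle $x=(I,\omega)$ of $P$, write $x\theta=(I,\omega\theta)$. By Corollary \ref{orient}, the class $[x\theta]\in E(R,Q)$ does not depend on $\theta$. By condition (1) it is additive on disjoint cycles. We must show that $[Z(\alpha)\theta]=[Z(\alpha')\theta]$ for generic sections $\alpha,\alpha'$ of $P$.

Choose $\gamma$ as in Lemma \ref{third}, with $w=\varnothing$. Put $\fc=\fd(\alpha,\gamma)\cap\fd(\gamma,\alpha')$. Then $\dim R/\fc\le d-n+1$, so we may pick $\theta\in\Theta(\fc^2)$. Let $\tilde\alpha,\tilde\gamma,\tilde\alpha'\in Q^*$ be lifts of $\alpha\theta,\gamma\theta,\alpha'\theta$ from $R/\fc^2$. Then
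\[
\fc\subset\fd(\tilde\alpha,\tilde\gamma)+\fc^2,\qquad\fc\subset\fd(\tilde\gamma,\tilde\alpha')+\fc^2,
\]
and $Z_\fc(\tilde\alpha)=Z(\alpha)\theta$ and $Z_\fc(\tilde\alpha')=Z(\alpha')\theta$.

By Lemma \ref{gp}, we may choose $\tilde\alpha$ so that its zeros outside $V(\fc)$ have height at least $n$. Then $Z(\tilde\alpha)=Z(\alpha)\theta+y$, where $y$ is a cycle of $Q$ disjoint from $\fc$. Proposition \ref{split}, applied to $\tilde\alpha$ and $\tilde\gamma$, gives a section $\gamma_1\equiv\tilde\gamma$ modulo $\fc^2$ with $Z(\gamma_1)=Z_\fc(\gamma_1)+y$. Applied to $\gamma_1$ and $\tilde\alpha'$, it shows that $Z(\alpha')\theta+y$ is global. Hence
\[
[Z(\alpha)\theta]=e(Q)-[y]=[Z(\alpha')\theta].
\]
So $\Theta^*$ is a well-defined homomorphism. The inverses of the members of $\Theta$ form a matching from $P$ to $Q$, which induces the inverse map.
\end{proof}

Theorem \ref{B} now follows from the next lemma.

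\begin{lemma}\label{matchings}
\begin{enumerate}
\item Let $\rho:Q\oplus R^k\to P\oplus R^k$ be an isomorphism. Let $\Theta(\fb)$ be the set of isomorphisms $\theta:Q/\fb Q\to P/\fb P$ such that $\rho^{-1}(\theta\oplus1)$ has trivial class in $K_1(R/\fb)$. Then $\Theta$ is a matching.
\item Let $n=d$, and let $\chi:\wedge^dQ\to\wedge^dP$ be an isomorphism. Let $\Theta(\fb)$ be the set of isomorphisms $\theta$ with $\wedge^d\theta=\chi$ modulo $\fb$. Then $\Theta$ is a matching.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Only non-emptiness needs proof. Work over $S=R/\fb$, which has dimension at most $n-2$. Let $\pi$ denote the last coordinate on either side. By Lemma \ref{range} with $\fj=S$, there is a product of transvections $\eta$ with $\pi\rho\eta=\pi$. So $\rho\eta$ restricts to an isomorphism $\rho_1$ between the kernels of $\pi$. The automorphism $(\rho\eta)^{-1}(\rho_1\oplus1)$ is the identity on $\ker\pi$ and on the quotient, so it has trivial class in $K_1(S)$. Repeating this $k$ times gives an element of $\Theta(\fb)$.

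(2) Over a ring of dimension at most one, a projective module is the sum of its determinant and a free module. So an isomorphism $\theta$ exists, and we can correct its determinant by scaling a free summand. If $\hh\fb\ge d$, then $R/\fb$ is Artinian, and automorphisms of determinant one are elementary.
\end{proof}

\section{Applications}\label{apps}

Suppose that $F$ is a module of rank $n$ with a unimodular element. Then $e(F)=0$, so the relations of $E(R,F)$ say that global cycles vanish. Every cycle is the sum of its connected components. By Corollary \ref{orient}, its class does not change when the orientation is composed with an elementary automorphism.

For $n=d$ and $F=L\oplus R^{d-1}$, these are exactly the generators and relations of the group $E^d(R,L)$ of \cite{BS00}. For $F=R^n$ they are those of the group $E^n(R)$ of \cite{BS02}. Thus
\[
E(R,L\oplus R^{d-1})=E^d(R,L)\qquad\text{and}\qquad E(R,R^n)=E^n(R).
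\]

\subsection{Modules of top rank}

\begin{theorem}\label{top}
Let $R$ be a ring of dimension $d\ge3$. Let $P$ be a projective $R$-module of rank $d$, with an isomorphism $\chi:L\to\wedge^dP$, and put $F=L\oplus R^{d-1}$. Let $\alpha:P\onto I$ be a surjection with $\hh I\ge d$, and let $\theta:F/IF\to P/IP$ be an isomorphism of determinant $\chi$.
\begin{enumerate}
\item The class $e(P,\chi)=[(I,\bar\alpha\theta)]\in E^d(R,L)$ does not depend on $\alpha$ or $\theta$.
\item Let $\hh J\ge d$, let $\omega:P\onto J/J^2$, and let $\theta':F/JF\to P/JP$ be an isomorphism of determinant $\chi$. Then $\omega$ lifts to a surjection $P\onto J$ if and only if $[(J,\omega\theta')]=e(P,\chi)$.
\item $P$ has a unimodular element if and only if $e(P,\chi)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the matching $\Theta$ of Lemma \ref{matchings}(2), we have $e(P,\chi)=\Theta^*e(P)$. Apply Theorems \ref{inv} and \ref{main}.
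\end{proof}

\subsection{Stably free modules and unimodular rows}

\begin{theorem}\label{sf}
Let $2n\ge d+3$, and let $\rho:R^n\oplus R^k\to P\oplus R^k$ be an isomorphism. Let $\Theta$ be the associated matching, and put $e(P,\rho)=\Theta^*e(P)\in E^n(R)$. Then $P$ has a unimodular element if and only if $e(P,\rho)=0$. More generally, an ideal $I$ of height $n$ is a quotient of $P$ if and only if $[(I,\omega)]=e(P,\rho)$ for some $\omega:R^n\onto I/I^2$.
\end{theorem}

\begin{proof}
Every orientation $R^n\onto I/I^2$ has the form $\omega'\theta$, with $\omega':P\onto I/I^2$ and $\theta\in\Theta(I)$. Apply Theorems \ref{inv} and \ref{main}.
\end{proof}

\begin{corollary}
Let $2n\ge d+3$. There is a map
\[
\Um_{n+1}(R)/\El_{n+1}(R)\longrightarrow E^n(R)
\]
which vanishes at the orbit of a row $v:R^{n+1}\to R$ if and only if $\ker v$ has a unimodular element.
\end{corollary}

\begin{proof}
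A section of $v$ gives an isomorphism $\rho:R^n\oplus R\to\ker v\oplus R$. Send $v$ to $e(\ker v,\rho)$. Changing the section alters $\rho$ by a transvection. Replacing $v$ by $v\epsilon$, with $\epsilon$ elementary, and identifying the two kernels through $\epsilon$, alters $\rho$ by $\epsilon$. Neither change affects the matching.
\end{proof}

\subsection{Modules with a common quotient ideal}
We finish with a consequence whose statement does not mention Euler class groups.

\begin{corollary}
Let $P$ and $Q$ have rank $n$ with $2n\ge d+3$, and let $\Theta$ be one of the matchings of Lemma \ref{matchings}. Suppose that there are surjections $\alpha:P\onto I$ and $\beta:Q\onto I$, with $\hh I\ge n$, such that $\alpha\theta\equiv\beta$ modulo $I^2$ for some $\theta\in\Theta(I)$. Then an ideal of height at least $n$ is a quotient of $P$ if and only if it is a quotient of $Q$. In particular, $P$ has a unimodular element if and only if $Q$ has one.
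\end{corollary}

\begin{proof}
The hypothesis gives $\Theta^*e(P)=e(Q)$. By Theorems \ref{main} and \ref{inv}, a cycle $x$ of $P$ is then global if and only if the cycle $x\theta$ of $Q$ is global.
\end{proof}

\end{document}
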